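\documentclass{amsart}

\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\swapnumbers
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{maintheorem}[subsubsection]{Main Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{ques}[subsubsection]{Question}
\theoremstyle{definition}
\newtheorem{defn}[subsubsection]{Definition}
\newtheorem{remark}[subsubsection]{Remark}

\def\AA{\mathbb{A}}
\def\FF{\mathbb{F}}
\def\LL{\mathbb{L}}
\def\PP{\mathbb{P}}
\def\QQ{\mathbb{Q}}
\def\ZZ{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Qlbar}{\overline{\QQ}_\ell}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\Mexp}{\mathcal{M}^{\exp}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\frB}{\mathfrak{B}}
\newcommand{\frE}{\mathfrak{E}}
\newcommand{\frN}{\mathfrak{N}}
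\newcommand{\frX}{\mathfrak{X}}
\newcommand{\frY}{\mathfrak{Y}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\pair}[1]{\langle #1\rangle}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\Av}{Av}

\title[Motivic multiplication kernels]{Motivic multiplication kernels for $\GL_n$\\ and a question of Kontsevich}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14D24, 11F70, 14E18}
\keywords{multiplication kernels, motivic functions, Langlands correspondence}

\begin{document}

\begin{abstract}
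For a pointed smooth projective curve of any genus and any rank $n$ prime to the characteristic, we construct a commutative algebra whose structure constants lie in the localized Grothendieck ring of varieties. Over a finite field, counting points turns it into the algebra of functions on the set of Frobenius-fixed local systems of rank $n$ whose monodromy at the marked point is a scalar of order $n$. This answers a question of Kontsevich for these local systems, in all ranks and genera. We also construct a motivic multiplication on automorphic functions of Gelfand--Graev level, with any positive number of rational punctures.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Kontsevich's question}
Fix a curve over $\FF_q$, a rank $n$ and, if the curve has punctures, the local monodromy at each of them. Let $X_m$ be the finite set of irreducible $\Qlbar$-local systems of this type on the geometric curve which are fixed by the $m$-th power of Frobenius. For a projective curve and $n=1$, the set $X_m$ is the spectrum of the group algebra of $J(\FF_{q^m})$, where $J$ is the Jacobian. Thus one algebraic object, the addition law of $J$, governs all the sets $X_m$. Kontsevich conjectured that a similar object exists in higher rank.

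\begin{ques}[Kontsevich {\cite[Section 2]{Ko}}]\label{q:K}
Is there a commutative algebra $A$ in the tensor category of motivic function spaces over $\FF_q$ such that, for every $m$, the algebra obtained from $A$ by counting points over $\FF_{q^m}$ is semisimple with spectrum $X_m$?
\end{ques}

The structure constants of such an algebra form a \emph{multiplication kernel}. We construct one in every rank and genus, for the twisted local systems defined below.

\subsubsection{Motivic function spaces}\label{sss:cat}
For a noetherian scheme $V$, consider the Grothendieck ring of $V$-schemes of finite type. As is usual in positive characteristic, we identify $[Y']$ with $[Y]$ if there is a radicial surjective $V$-morphism $Y'\to Y$. Let $\LL$ be the class of the affine line. Inverting $\LL$ and all $\LL^i-1$ with $i\geq1$ gives the ring $\calM(V)$ of \emph{motivic functions} on $V$. We write push-forward of motivic functions as an integral.

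Let $k$ be a perfect field. For $k$-schemes of finite type, regard $\calM(V\times V')$ as the group of morphisms from $V$ to $V'$, with composition
\[
(\alpha,\beta)\mapsto\int_{v'}\alpha(v,v')\beta(v',v'').
\]
Let $\calC_k$ be the idempotent completion of this category. The product of schemes makes it a symmetric tensor category. This is the version of Kontsevich's category that we use. If $k=\FF_q$, counting points gives tensor functors $\phi_m$ from $\calC_k$ to $\QQ$-vector spaces, with $\phi_m(V)$ the space of functions on $V(\FF_{q^m})$.

\subsubsection{Twisted local systems}\label{sss:tw}
Let $C$ be a smooth projective geometrically connected curve of genus $g$ over $k$, let $\infty\in C(k)$, and let $n\geq1$ be invertible in $k$. When $k=\FF_q$, fix a prime $\ell\nmid q$. A \emph{twisted local system} is a $\Qlbar$-local system of rank $n$ on $(C-\infty)_{\overline k}$ on which the inertia group at $\infty$ acts through a scalar character of exact order $n$. Its projectivization is unramified on all of $C$. These objects are the $\ell$-adic counterparts of the points of the twisted character varieties studied in \cite{HRV}.

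Every twisted local system is irreducible. Indeed, the determinant of a subsystem of rank $j$ is tame at $\infty$ and unramified elsewhere. It is therefore unramified, which forces $n\mid j$. From now on, $X_m$ denotes the set of isomorphism classes of twisted local systems fixed by the $m$-th power of Frobenius.

\subsection{Main results}

\begin{maintheorem}\label{th:main}
Let $k,C,\infty$ and $n$ be as above. There is a commutative, associative, unital, $\ZZ/n\ZZ$-graded algebra $A=\bigoplus_d A_d$ in $\calC_k$ with the following properties.
\begin{enumerate}
\item The object $A$ is a direct summand of the function space of a moduli stack of rank $n$ bundles on $C$. The Hecke operators act on it by $A$-module endomorphisms.
\item Suppose $k=\FF_q$. For every $m\geq1$ the algebra $\phi_m(A_0)$ is semisimple, and the Langlands correspondence gives a $\Gal(\FF_{q^m}/\FF_q)$-equivariant bijection
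\[
\Hom_{\QQ\text{-}\mathrm{alg}}(\phi_m(A_0),\Qlbar)\cong X_m.
\]
\end{enumerate}
In particular, Question \ref{q:K} has an affirmative answer in $\calC_{\FF_q}$ for twisted local systems.
\end{maintheorem}

The algebra axioms are identities between classes of varieties, and they hold in characteristic zero as well. Lafforgue's theorem is used only to identify the spectrum in (2). Over a finite field the functions in $A$ are supported on absolutely indecomposable bundles (Remark \ref{r:ind}), so one may think of $A$ as an addition law for such bundles.

For punctured curves no twist is needed, provided we allow exponentials and a stack that is only locally of finite type. The terms in the next statement are defined in Sections \ref{ss:mot} and \ref{ss:tame}.

\begin{theorem}\label{th:tame}
Let $S\subset C(k)-\{\infty\}$ be finite and nonempty. The exponential motivic functions of bounded support on the moduli stack of rank $n$ bundles, with Gelfand--Graev level at $S$, carry a commutative, associative, unital multiplication. It is given by an exponential motivic kernel, and the Hecke operators away from $S$ act by module endomorphisms. Over a finite field the resulting algebra is isomorphic to the algebra of operators generated by these Hecke operators.
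\end{theorem}

We do not settle Question \ref{q:K} for untwisted local systems on a projective curve. In that case we obtain only a motivic product formula for cuspidal eigenforms (Proposition \ref{p:untw}).

\subsubsection{Known cases}
Apart from rank one, the basic example in \cite{Ko} concerns rank two on $\PP^1$ minus four points. Further kernels for rank two systems on $\PP^1$ are studied by Kontsevich and Odesskii \cite{KO}, and by Golyshev, Mellit, Rubtsov and van Straten \cite{GMRS}. For $\PGL_2$ in arbitrary genus, a kernel of theta type was proposed by Gaiotto; see the survey \cite{BK}. We know of no earlier construction valid in all ranks and genera.

Question \ref{q:K} also predicts a Lefschetz-type formula for $\#X_m$. This numerical problem was formulated by Deligne \cite{De2}, and was solved for unramified local systems by Yu \cite{Yu}.

\subsection{The case of rank two}
Here is what the construction gives for $n=2$. This illustration is not used later. Let $\Omega$ be the canonical bundle of $C$, and let $\psi$ denote the additive character. Let $P_0$ be the Poincar\'e function, obtained by summing the extensions of $\calO$ by $\Omega$ against $\psi$. For an effective divisor $\Delta$, let $H_\Delta$ be the Hecke operator that sums over all modifications with determinant divisor $\Delta$.

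Let $E$ be an extension of a line bundle $M$ by $\Omega$, with class $\xi\in H^0(C,M)^*$. After projection to twisted functions, the delta function at $E$ is the image of $P_0$ under the operator
\begin{equation}\label{eq:rk2}
\LL^{g-1-\deg M}\int_{0\neq s\in H^0(C,M)}\psi(-\pair{s,\xi})\,[a(s)]\,H_{\dv(s)}.
\end{equation}
The factor $[a(s)]$ stands for the quadratic character of the leading coefficient of $s$ at $\infty$. If $P_0$ is taken as the unit, then \eqref{eq:rk2} has to be the operator of multiplication by this delta function. Its matrix entry between bundles $E'$ and $E''$ is, up to elementary factors, the integral of $\psi(-\pair{\det\varphi,\xi})$ over injective maps $\varphi:E'\to E''$. The phase is a quadratic form in $\varphi$, as in a theta function. In higher rank we keep the definition by operators and do without a closed formula.

\subsection{The general construction}
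A cyclic module over a commutative ring is itself a commutative ring. We show that twisted automorphic functions form a cyclic module over the Hecke operators, by an argument that takes place entirely in the Grothendieck ring.

\noindent{\bf Step I.} We consider bundles $E$ with a basis of $(\det E)_\infty$. An idempotent selects the functions on which $\Gm$ acts through characters of order $n$. Scaling a proper subbundle shows that all such functions are cuspidal (Proposition \ref{p:cusp}). Vanishing forced by a character of a connected automorphism group is also the mechanism of the cleanness theorems in \cite{HNY} and \cite{Yun}.

\noindent{\bf Step II.} We recover a twisted function from its pairings with Poincar\'e functions (Theorem \ref{th:exp}). This is a motivic form of the Fourier expansion of Piatetski-Shapiro \cite{PS} and Shalika \cite{Sh}. We use the geometric description of that expansion due to Drinfeld \cite{Dr} and Laumon \cite{Lau}; see also \cite{FGV}, and \cite{Be} for a categorical version.

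\noindent{\bf Step III.} We obtain all Poincar\'e functions from $P_0$ by Hecke operators (Theorem \ref{th:tri}). Over a finite field this follows from the Casselman--Shalika formula \cite{CS}. We need only the unitriangular shape of that formula, and prove it directly for motivic functions.

\noindent{\bf Step IV.} Multiplying $P_0$ by a Gauss sum gives a cyclic vector free of exponentials. We then remove the exponentials from all the formulas and define the product (Section \ref{ss:mult}).

\noindent{\bf Step V.} We compute the spectrum over finite fields (Section \ref{s:spec}).

Section \ref{s:var} treats the punctured case and the untwisted product formula.

\section{The automorphic functions}

Throughout, $K$ denotes a perfect field containing $k$. Stacks are algebraic, locally of finite type over the base field, and have affine stabilizers.

\subsection{Motivic functions}\label{ss:mot}
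We recall the standard formalism. See \cite{HK,CL} for exponentials and \cite{Jo,Ek} for stacks.

\subsubsection{Exponentials}
The ring $\Mexp(V)$ is defined in the same way as $\calM(V)$, using pairs $[Y,h]$ with $h$ a regular function on $Y$, and the extra relations $[Y\times\AA^1,\mathrm{pr}_2]=0$. In a product of pairs the functions are added. For a regular function $h$ on $V$ we write $\psi(h)=[V,h]$. If $W$ is a finite-dimensional $K$-vector space and $\lambda\in W^*$, then
\begin{equation}\label{eq:orth}
\int_{w\in W}\psi(\lambda(w))=\LL^{\dim W}\one_{\lambda=0}.
\end{equation}
Fourier inversion on $W$ follows from \eqref{eq:orth} in the usual way.

The formula
\begin{equation}\label{eq:r}
r[Y,h]=[\{h=0\}]-(\LL-1)^{-1}[\{h\neq0\}]
\end{equation}
respects all the relations. It defines an $\calM(V)$-linear retraction $r:\Mexp(V)\to\calM(V)$ which commutes with pull-back and push-forward. We therefore view $\calM(V)$ as a subring of $\Mexp(V)$.

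\begin{lemma}\label{l:pt}
Let $V$ be of finite type over a field. An element of $\Mexp(V)$ is zero if it vanishes at every point of $V$ with values in a perfect field.
\end{lemma}
\begin{proof}
This is the argument of \cite[Lemma 1.1.8]{CL}. We may assume that $V$ is integral. Vanishing over the perfect closure of the function field involves finitely many schemes, morphisms and denominators. It therefore holds over some $V'$ which is finite, radicial and surjective over a dense open subset $V_0\subset V$. Pushing forward gives vanishing on $V_0$. Now apply noetherian induction.
\end{proof}

\subsubsection{Stacks}
A motivic function on a stack $\frX$ is a family of motivic functions on the finite type schemes over $\frX$, compatible with pull-back. By Lemma \ref{l:pt}, an identity between such functions can be checked at $K$-points. We will do this without further comment.

A stack of finite type has a finite stratification by quotients $[W/\GL_N]$ \cite[Proposition 3.5.9]{Kr}. The integral of $f$ over such a stratum is defined as $[\GL_N]^{-1}\int_Wf$. Since $\GL_N$-torsors are Zariski locally trivial, the result does not depend on the presentation. The same definition over a base gives push-forward along morphisms of finite type, satisfying base change, the projection formula and Fubini's theorem. We also integrate over constructible subsets, and use maps which are morphisms on each stratum of a constructible partition.

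A function has \emph{bounded support} if it vanishes outside an open substack of finite type. We put $\pair{f,f'}=\int ff'$ when one of the factors has bounded support. We write $\vol(\frX)=\int_{\frX}1$, and $\Av_{\frX}=\vol(\frX)^{-1}\int_{\frX}$ when the volume is invertible. \emph{All functions are allowed to depend motivically on a parameter in an auxiliary stack of finite type.}

\subsubsection{The object attached to a stack}\label{sss:obj}
Let $\frX$ be of finite type. Let $p:W\to\frX$ be the disjoint union of the atlases of its strata, and let $\mathrm{w}\in\calM(W)$ equal $[\GL_N]^{-1}$ on each of them. Then $p_!\mathrm{w}=1$. Kernels on products of stacks compose by integration, and the identity kernel is $[\Isom(x,y)]$. The rule
\[
\alpha\in\calM(\frX\times\frX')\ \mapsto\ \alpha(pv,p'v')\,\mathrm{w}'(v')\in\calM(W\times W')
\]
respects composition and external products. Hence a stack of finite type with an idempotent kernel defines an object of $\calC_k$. An algebra structure given by kernels on the stack defines an algebra in $\calC_k$.

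\subsubsection{Extensions}\label{sss:ext}
For vector bundles $F,G$ on $C_K$, the stack of extensions of $G$ by $F$ is $[\Ext^1(G,F)/\Hom(G,F)]$. By Riemann--Roch, its volume is a power of $\LL$ that depends only on ranks and degrees. Averaging over this stack is the same as averaging over the vector space $\Ext^1(G,F)$. Consequently an average over a stack of filtered bundles with given graded pieces can be computed one extension at a time, with any bracketing.

\subsection{The moduli stack}

\subsubsection{Orientations}
Fix a uniformizer $\varpi$ at $\infty$, defined over $k$. An \emph{orientation} of a vector bundle $E$ on $C_K$ is a nonzero vector $\tau\in(\det E)_\infty$. If $E'\subset E$ is a subsheaf of the same rank, then $\det E'=(\det E)(-\Delta)$ for an effective divisor $\Delta$. Multiplication by $\varpi^{\ord_\infty\Delta}$ identifies the orientations of $E$ with those of $E'$. These identifications are transitive. In a family they are algebraic on the strata where $\ord_\infty\Delta$ is constant.

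Let $\frB$ be the stack of oriented bundles of rank $n$, modulo the action of $\ZZ$ generated by $(E,\tau)\mapsto(E(\infty),\tau)$. It is isomorphic to the stack of oriented bundles whose degree lies in any given set of $n$ consecutive integers. The degree of a point of $\frB$ is an element of $\ZZ/n\ZZ$. Let $\frB^\circ\subset\frB$ be the open substack where the largest and smallest Harder--Narasimhan slopes differ by at most $2gn$. It is of finite type.

\subsubsection{An idempotent}
For $a\in\Gm$ put $([a]f)(E,\tau)=f(E,a^{-1}\tau)$. For $j\geq0$ put
\[
e_j=\Av_{a\in\Gm}[a^j].
\]
An automorphism of $\Gm^2$ carries the character $(a,b)\mapsto a^ib^j$ to $(a,b)\mapsto a^{\gcd(i,j)}$. Hence $e_ie_j=e_{\gcd(i,j)}$. Define
\[
e=e_n\prod_{l\mid n,\ l\text{ prime}}(1-e_{n/l}).
\]
This is an idempotent, and
\begin{equation}\label{eq:ee}
ee_j=e\quad\text{if }n\mid j,\qquad ee_j=0\quad\text{otherwise}.
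\end{equation}
We call $f\in\Mexp(\frB)$ \emph{twisted} if $ef=f$.

\subsection{Cuspidality}

\begin{prop}\label{p:cusp}
Let $f$ be a twisted function.
\begin{enumerate}
\item Let $F,G$ be bundles on $C_K$ of positive ranks $j$ and $n-j$, and let $\tau$ be an orientation of $F\oplus G$. Write $E_\xi$ for the extension with class $\xi$. Then
\[
\Av_{\xi\in\Ext^1(G,F)}f(E_\xi,\tau)=0.
\]
\item The function $f$ vanishes outside $\frB^\circ$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) Denote the average by $\theta(\tau)$. Since $ef=f$, we have $e\theta=\theta$. Multiplication by a scalar $a$ on $F$ induces an isomorphism $(E_\xi,\tau)\cong(E_{a\xi},a^j\tau)$. Thus $\theta(a^j\tau)=\theta(\tau)$ for every nonzero $a$ in every perfect extension of $K$, and so $e_j\theta=\theta$. By \eqref{eq:ee}, $\theta=ee_j\theta=0$.

(2) If $E$ lies outside $\frB^\circ$, two consecutive Harder--Narasimhan slopes of $E$ differ by more than $2g-2$. Let $F$ be the corresponding step of the filtration, which is defined over $K$, and let $G=E/F$. Then $\Ext^1(G,F)=\Hom(F,G\otimes\Omega)^*=0$. Part (1) now says that $f(E,\tau)=0$.
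\end{proof}

\subsubsection{The object $A$}\label{sss:A}
Let $\delta(x,z)=\delta_x(z)$ be the result of applying $e$, in the variable $z$, to $[\Isom(x,z)]$. The latter function is symmetric and invariant under the diagonal action of $\Gm$, and each $e_j$ is unchanged by the substitution $a\mapsto a^{-1}$. Hence $\delta$ is symmetric and twisted in both variables. For every function $f$ we have
\begin{equation}\label{eq:delta}
\pair{f,\delta_z}=(ef)(z).
\end{equation}
By Proposition \ref{p:cusp}(2), $\delta$ is an idempotent kernel supported on $\frB^\circ\times\frB^\circ$. We define $A\in\calC_k$ to be the object $(\frB^\circ,\delta)$. It is graded by the degree of bundles modulo $n$.

\section{Construction of the algebra}

\subsection{Hecke operators}

\subsubsection{Definition}
Let $\Lambda$ be the scheme of $n$-tuples $D=(D_1,\dots,D_n)$ of effective divisors on $C$, and put $|D|=\sum D_i$. The part of $\Lambda$ where $\deg|D|$ is bounded is of finite type. We call $D$ \emph{dominant} if $D_1\leq\dots\leq D_n$. The dominant tuples form a closed subscheme $\Lambda^+$.

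For $D\in\Lambda^+(K)$ let $Q_D=\bigoplus_i\calO_{D_i}$. Every torsion quotient of a rank $n$ bundle on $C_K$ is isomorphic to exactly one $Q_D$. In a family, $D$ is a constructible function of the quotient, since it is determined by the Fitting ideals. We may thus define
\[
(T_Df)(E,\tau)=\int_{E'\subset E,\ E/E'\cong Q_D}f(E',\tau),
\]
an integral over a constructible subset of a Quot scheme. The result is motivic in $D$ as well.

A \emph{Hecke operator} is an operator of the form
\[
\int_{(D,a)\in\Lambda^+\times\Gm}\zeta(D,a)\,T_D[a],
\]
where the coefficient $\zeta$ is an exponential motivic function of bounded support, possibly depending on parameters.

\begin{lemma}\label{l:comm}
Any two Hecke operators commute. In particular, Hecke operators preserve twisted functions.
\end{lemma}
\begin{proof}
It is clear that $[a]$ commutes with $T_D$. For the operators $T_D$ we use the duality argument that proves commutativity of the Hall algebra \cite[Chapter II]{Ma}. By Fubini's theorem,
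\[
(T_DT_{D'}f)(E,\tau)=\int_{E''\subset E}H(E/E'';D,D')\,f(E'',\tau).
\]
Here $H(R;D,D')$ is the class of the constructible set of subsheaves $R'\subset R$ with $R'\cong Q_{D'}$ and $R/R'\cong Q_D$. Over a field, every torsion sheaf $R$ is isomorphic to its dual $R^\vee=\mathcal{E}xt^1(R,\calO)$. The map $R'\mapsto(R/R')^\vee$ is an isomorphism between the schemes of subsheaves of $R$ and of $R^\vee$, and it exchanges the types of the subsheaf and the quotient. Hence $H(R;D,D')=H(R;D',D)$ at every $K$-point.
\end{proof}

\subsection{Poincar\'e functions}\label{ss:poinc}

\begin{defn}
Let $1\leq j\leq n$. A \emph{flag of length $j$} in a rank $n$ bundle $E$ is a chain of subbundles $0=E_0\subset E_1\subset\dots\subset E_j\subset E$, with $E_i$ of rank $i$, together with nonzero maps
\[
s_i:\Omega^{n-i}\to E_i/E_{i-1}\qquad(1\leq i\leq j).
\]
Its \emph{type} is the tuple of divisors $D_i=\dv(s_i)$. The flag is \emph{dominant} if $D_1\leq\dots\leq D_j$, and \emph{complete} if $j=n$.
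\end{defn}

The map $s_i$ identifies $E_i/E_{i-1}$ with $L_i=\Omega^{n-i}(D_i)$. For a dominant flag $\sigma$ of length $j$ and for $i<j$, let $h_i(\sigma)$ be the image of the class of $E_{i+1}/E_{i-1}$ under
\[
\Ext^1(L_{i+1},L_i)=H^1(C_K,\Omega(D_i-D_{i+1}))\to H^1(C_K,\Omega)=K.
\]
Put $h(\sigma)=\sum_{i<j}h_i(\sigma)$.

Let $N=n(n-1)/2$. A complete flag $\sigma$ of type $D$ identifies $\det E$ with $\Omega^N(|D|)$. It therefore defines the orientation $\tau(\sigma)=\varpi^{-\ord_\infty|D|}(d\varpi)^N$.

For dominant $D$, let $\frN_D$ be the stack of bundles with a complete flag of type $D$. Its volume is a power of $\LL$. The \emph{Poincar\'e function} $P_D$ is the push-forward of $\psi(h)$ along the map $\frN_D\to\frB$, $(E,\sigma)\mapsto(E,\tau(\sigma))$. It has bounded support, lies in degree $\deg|D|$ modulo $n$, and is motivic in $D$. If $\deg E=\deg\Omega^N(|D|)$, then $P_D(E,\tau)$ is the integral of $\psi(h(\sigma))$ over the complete flags $\sigma$ of type $D$ in $E$ with $\tau(\sigma)=\tau$.

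\begin{theorem}\label{th:exp}
There is a function $\kappa\in\Mexp(\frB^\circ\times\Lambda^+\times\Gm)$ of bounded support such that
\[
f(x)=\int_{D,a}\kappa(x,D,a)\,\pair{[a]P_D,f}\qquad(x\in\frB^\circ)
\]
for every twisted function $f$. Moreover, $\kappa(x,D,a)=0$ unless $\deg|D|\equiv\deg x\pmod n$.
\end{theorem}

For $D\in\Lambda$ put $w(D)=\sum_i i\deg D_i$.

\begin{theorem}\label{th:tri}
There is a function $\nu\in\Mexp(\Lambda^+\times\Lambda^+)$, supported on the pairs $(D,D')$ with $|D'|=|D|$ and $w(D')<w(D)$, such that
\[
T_DP_0=P_D+\int_{D'\in\Lambda^+}\nu(D,D')P_{D'}.
\]
\end{theorem}

We prove these theorems in Sections \ref{ss:pfexp} and \ref{ss:pftri}. First we use them to construct the multiplication.

\subsection{The multiplication}\label{ss:mult}

\subsubsection{The unit}
For $b\in\Gm$, define $P_0^{(b)}$ in the same way as $P_0$, with $\psi(bh)$ in place of $\psi(h)$. Replacing each $s_i$ by $b^{i-1}s_i$ multiplies $h(\sigma)$ by $b$ and $\tau(\sigma)$ by $b^N$. Hence
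\begin{equation}\label{eq:scale}
P_0^{(b)}=[b^{-N}]P_0.
\end{equation}
Consider the Gauss sum operators
\[
\gamma=-\int_{b\in\Gm}\psi(-b)[b^{-N}],\qquad\gamma'=-\int_{b\in\Gm}\psi(b)[b^{N}].
\]
By \eqref{eq:scale} and \eqref{eq:orth}, $\gamma P_0$ is the push-forward from $\frN_0$ of
\[
-\int_{b\in\Gm}\psi(b(h-1))=1-\LL\one_{h=1}.
\]
Thus the twisted function
\[
u=e\gamma P_0
\]
belongs to $\calM(\frB)$. It will be the unit of $A$.

Using the ratio $t$ of the two variables of integration as a coordinate, we find
\[
\gamma'\gamma=\int_{t\in\Gm}[t^N]\int_{b\in\Gm}\psi(b(t-1))=\LL-(\LL-1)e_N.
\]
By \eqref{eq:ee}, this operator acts on twisted functions by $\LL^\epsilon$, where $\epsilon=0$ if $n\mid N$ and $\epsilon=1$ otherwise. Therefore
\begin{equation}\label{eq:unit}
eP_0=\LL^{-\epsilon}\gamma'u.
\end{equation}

\begin{prop}\label{p:cyc}
There is a family of Hecke operators $Z_x$, $x\in\frB^\circ$, with coefficient in $\calM(\frB^\circ\times\Lambda^+\times\Gm)$, such that
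\[
\delta_x=Z_xu.
\]
The operator $Z_x$ shifts degrees by $\deg x$.
\end{prop}
\begin{proof}
Apply Theorem \ref{th:exp} to $f=\delta_z$, with $z$ as a parameter. By \eqref{eq:delta} and the symmetry of $\delta$,
\[
\delta_x=\int_{D,a}\kappa(x,D,a)\,[a]eP_D.
\]
When $\deg|D|$ is bounded, $w(D)$ takes finitely many values. The kernel $\nu$ is therefore nilpotent on this part of $\Lambda^+$, and $1+\nu$ has the inverse $\sum_{i\geq0}(-\nu)^i$. Theorem \ref{th:tri} gives
\begin{equation}\label{eq:inv}
P_D=\int_{D'}(1+\nu)^{-1}(D,D')\,T_{D'}P_0.
\end{equation}
Substituting \eqref{eq:inv} and \eqref{eq:unit}, we obtain a function $\zeta\in\Mexp(\frB^\circ\times\Lambda^+\times\Gm)$ of bounded support such that
\[
\delta_x=\int_{D,a}\zeta(x,D,a)\,T_D[a]u.
\]
It vanishes unless $\deg|D|\equiv\deg x$. The functions $\delta_x$ and $T_D[a]u$ contain no exponentials. Applying the retraction \eqref{eq:r} to both sides thus replaces $\zeta$ by $r(\zeta)$ and changes nothing else. Take $r(\zeta)$ as the coefficient of $Z_x$.
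\end{proof}

\subsubsection{Proof of Main Theorem \ref{th:main}(1)}\label{sss:formal}
For a twisted function $f$, with or without parameters, define the Hecke operator
\[
Z_f=\int_{x\in\frB^\circ}f(x)Z_x.
\]
Proposition \ref{p:cyc} and \eqref{eq:delta} give $Z_fu=f$. We set
\[
f\cdot f'=Z_ff'=Z_fZ_{f'}u.
\]
By Lemma \ref{l:comm} this product is commutative, and $u$ is a unit for it. Furthermore,
\[
(f\cdot f')\cdot f''=f''\cdot(f\cdot f')=Z_{f''}Z_fZ_{f'}u
\]
is symmetric in $f,f',f''$, so the product is associative. Every Hecke operator $Z$ satisfies $Z(f\cdot f')=Z_fZf'=f\cdot Zf'$.

The product is given by the kernel
\[
\mathcal K(x,y,z)=(\delta_x\cdot\delta_y)(z)\in\calM(\frB^\circ\times\frB^\circ\times\frB^\circ).
\]
This kernel is twisted in each variable and supported on $\deg z=\deg x+\deg y$. It is therefore a graded morphism $A\otimes A\to A$. Likewise $u$ is a morphism from the unit object to $A_0$. Apply the identities above to the functions $\delta_x,\delta_y,\delta_z$, with $x,y,z$ as parameters. We obtain the algebra axioms as identities of kernels. By Section \ref{sss:obj}, $A$ is an algebra in $\calC_k$. \qed

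\begin{remark}\label{r:unique}
The product does not depend on the choice of the operators $Z_x$. Indeed, suppose a commutative product has unit $u$ and commutes with Hecke operators. Then $f\cdot f'=(Z_fu)\cdot f'=Z_ff'$. For $n=1$ we recover the group algebra of the Jacobian.
\end{remark}

\subsection{Proof of Theorem \ref{th:exp}}\label{ss:pfexp}
Fix an oriented bundle $(E,\tau)$ over $K$.

\subsubsection{Partial Fourier coefficients}
Let $\sigma$ be a dominant flag of length $j$ in $E$. Let $\frE(\sigma)$ be the stack of bundles $E'$ with subbundles $E'_1\subset\dots\subset E'_{j-1}$ and isomorphisms
\[
E'_i/E'_{i-1}\cong L_i\quad(i<j),\qquad E'/E'_{j-1}\cong E/E_{j-1}.
\]
Taking the preimage $E'_j$ of $E_j/E_{j-1}$ gives a flag $\sigma'$ of length $j$ in $E'$, of the same type as $\sigma$. Since $\det E'=\det E$, we may use $\tau$ to orient $E'$. Define
\[
f_j(\sigma)=\psi(-h(\sigma))\Av_{E'\in\frE(\sigma)}\psi(h(\sigma'))f(E',\tau).
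\]
For $j=1$ we get $f_1(\sigma)=f(E,\tau)$. For $j=n$, let $D$ be the type of $\sigma$ and write $\tau=a(\sigma)\tau(\sigma)$. Then $\frE(\sigma)=\frN_D$, so
\begin{equation}\label{eq:last}
f_n(\sigma)=\psi(-h(\sigma))\vol(\frN_D)^{-1}\pair{[a(\sigma)]P_D,f}.
\end{equation}

\begin{lemma}\label{l:step}
For $j<n$ we have $f_j(\sigma)=\int_{\sigma^+}f_{j+1}(\sigma^+)$, where $\sigma^+$ runs over the dominant flags of length $j+1$ in $E$ that extend $\sigma$.
\end{lemma}
\begin{proof}
Let $G=E/E_j$ and $W=\Ext^1(G,L_j)$. Let $\xi_0\in W$ be the class of $E/E_{j-1}$. For $\xi\in W$, let $\Phi(\xi)$ be the average appearing in the definition of $f_j(\sigma)$, formed with the extension of class $\xi$ in place of $E/E_{j-1}$. Thus $f_j(\sigma)=\psi(-h(\sigma))\Phi(\xi_0)$. Fourier inversion gives
\begin{equation}\label{eq:four}
\Phi(\xi_0)=\int_{s\in W^*}\psi(-\pair{s,\xi_0})\,\widehat\Phi(s),\qquad
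\widehat\Phi(s)=\Av_{\xi\in W}\psi(\pair{s,\xi})\Phi(\xi).
\end{equation}
Let $\frY$ be the stack of filtered bundles $E'$ with successive quotients $L_1,\dots,L_j,G$. By Section \ref{sss:ext},
\[
\widehat\Phi(s)=\Av_{E'\in\frY}\psi\bigl(h(\sigma')+\pair{s,\xi(E')}\bigr)f(E',\tau),
\]
where $\xi(E')$ is the class of $E'/E'_{j-1}$.

Suppose $s=0$. The number $h(\sigma')$ depends only on the filtered bundle $E'_j$. We may therefore fix this bundle and average $f$ over the extensions of $G$ by $E'_j$ first. That average vanishes by Proposition \ref{p:cusp}(1). Hence $\widehat\Phi(0)=0$.

By Serre duality, $W^*=\Hom(\Omega^{n-j-1}(D_j),G)$, and $\pair{s,\xi}\in H^1(\Omega)$ is the class of the pull-back of $\xi$ along $s$. Suppose $s\neq0$. The saturation of its image defines $E_{j+1}/E_j$, and its restriction to $\Omega^{n-j-1}$ defines $s_{j+1}$, with $D_{j+1}\geq D_j$. This is a constructible bijection from $W^*-\{0\}$ to the set of flags $\sigma^+$. Under it we have $\frY=\frE(\sigma^+)$, and the pairing with $s$ is the function $h_j$. So the term of \eqref{eq:four} indexed by $s$, multiplied by $\psi(-h(\sigma))$, equals $f_{j+1}(\sigma^+)$.
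\end{proof}

\subsubsection{End of the proof}\label{sss:end}
Represent the points of $\frB^\circ$ by bundles whose degrees lie in a fixed set of $n$ consecutive integers. Choose these integers so large that
\[
b(E)=\dim\Hom(\Omega^{n-1},E)
\]
is positive by Riemann--Roch. The flags of length one in $E$ correspond to the nonzero elements of this space. Iterate Lemma \ref{l:step} and integrate over these flags. We get
\[
f(E,\tau)=(\LL^{b(E)}-1)^{-1}\int_\sigma f_n(\sigma),
\]
where $\sigma$ runs over the complete dominant flags in $E$.

The type $D$ of such a flag satisfies $\deg|D|=\deg E-n(n-1)(g-1)$. Hence the triples $(E,\tau,\sigma)$ form a stack of finite type. Let $\kappa$ be the push-forward of
\[
(\LL^{b(E)}-1)^{-1}\vol(\frN_D)^{-1}\psi(-h(\sigma))
\]
from this stack along the map $(E,\tau,\sigma)\mapsto((E,\tau),D,a(\sigma))$. It is a motivic function because $b(E)$ is constructible. The theorem now follows from \eqref{eq:last}. \qed

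\subsection{Proof of Theorem \ref{th:tri}}\label{ss:pftri}
Fix $D\in\Lambda^+(K)$ and an oriented bundle $(E,\tau)$ over $K$. Both sides of the formula lie in degree $\deg|D|$, so we may assume $\deg E=\deg\Omega^N(|D|)$.

\subsubsection{Saturating the flag}
By definition, $(T_DP_0)(E,\tau)$ is the integral of $\psi(h(\sigma'))$ over the pairs $(E',\sigma')$, where $E/E'\cong Q_D$ and $\sigma'$ is a complete flag of type $0$ in $E'$ with $\tau(\sigma')=\tau$. Saturating $\sigma'$ in $E$ gives a complete flag $\sigma$ with $\tau(\sigma)=\tau$. Its type $D'$ satisfies $|D'|=|D|$, but need not be dominant. Hence
\begin{equation}\label{eq:I}
(T_DP_0)(E,\tau)=\int_\sigma I(\sigma),\qquad I(\sigma)=\int_{E'\in Y(\sigma)}\psi(h(\sigma')).
\end{equation}
Here $Y(\sigma)$ is the set of subsheaves $E'\subset E$ with $E/E'\cong Q_D$ whose graded pieces, for the filtration induced by $\sigma$, are the subsheaves $\Omega^{n-i}$ of $L'_i=\Omega^{n-i}(D'_i)$.

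Let $c(D,D')$ be the value of $I$ at the standard flag of the split bundle $\bigoplus L'_i$. It is a motivic function of $(D,D')$.

\begin{lemma}\label{l:equiv}
If $D'$ is dominant, then $I(\sigma)=c(D,D')\psi(h(\sigma))$. Otherwise $I(\sigma)=0$.
\end{lemma}
\begin{proof}
Choose a splitting of $\sigma$ at the generic point of $C_K$, and a splitting over each completed local ring $\widehat\calO_x$. The two splittings differ at $x$ by an upper unitriangular matrix $v_x$. Its entries $(v_x)_{i,i+1}$ are meromorphic differentials, and they are regular for almost all $x$. For such a family of matrices put
\[
\rho(v)=\sum_x\sum_{i<n}\Res_x(v_x)_{i,i+1}\in K,
\]
where $\Res_x$ includes the trace to $K$. Then $\rho(vv')=\rho(v)+\rho(v')$.

The adele $((v_x)_{i,i+1})_x$ represents the class of $E_{i+1}/E_{i-1}$; this fixes our sign convention for extension classes. In particular $\rho(v)=h(\sigma)$ if $D'$ is dominant.

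The local splittings identify $Y(\sigma)$ with the corresponding set $Y$ for the split bundle. Only finitely many jets of the splittings, at the points of $|D|$, enter this identification. Let $E''\in Y$, with its flag $\sigma''$. Its local lattices have the form $v'_x\bigl(\bigoplus\Omega^{n-i}\otimes\widehat\calO_x\bigr)$ with $v'_x$ unitriangular, and $h(\sigma'')=\rho(v')$. The corresponding $E'\in Y(\sigma)$ is described in the same way by the matrices $v_xv'_x$. So $h(\sigma')=\rho(v)+h(\sigma'')$, and
\begin{equation}\label{eq:Irho}
I(\sigma)=\psi(\rho(v))\,c(D,D').
\end{equation}
This proves the first assertion.

If $D'$ is not dominant, then $\ord_xD'_i>\ord_xD'_{i+1}$ for some $x$ and $i$. We can change the splitting at $x$ by any local section of
\[
\mathcal{H}om(L'_{i+1},L'_i)=\Omega(D'_i-D'_{i+1}).
\]
Such a section may have a simple pole, so the change adds an arbitrary $t\in K$ to $\rho(v)$. By \eqref{eq:Irho}, $I(\sigma)=\psi(t)I(\sigma)$. The same holds over every perfect extension of $K$. Averaging over $t\in\AA^1$ gives $I(\sigma)=0$.
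\end{proof}

By \eqref{eq:I} and Lemma \ref{l:equiv},
\[
T_DP_0=\int_{D'\in\Lambda^+}c(D,D')P_{D'}.
\]
It remains to show that $c$ is unitriangular. This is a statement about the geometric points of $Y$, so we may assume that $K$ is algebraically closed.

\subsubsection{Triangularity}
Suppose $Y\neq\emptyset$. Then $Q_D$ has a filtration with successive quotients $\calO_{D'_1},\dots,\calO_{D'_n}$. Fix a point $x$, and let $d_i$ and $d'_i$ be the multiplicities of $D_i$ and $D'_i$ at $x$. The last $j$ steps of the filtration form a quotient of $(Q_D)_x$ generated by $j$ elements. The length of such a quotient is at most the sum of the $j$ largest $d_i$. Thus
\[
\sum_{i>n-j}d'_i\leq\sum_{i>n-j}d_i\qquad(1\leq j\leq n).
\]
Summing over $j$ and $x$ gives $w(D')\leq w(D)$, with equality only if $D'=D$.

\subsubsection{The diagonal}
Let $D'=D$ and $E''\in Y$. At a point $x$ with uniformizer $t$, choose generators $b_i$ of $L'_i$. The quotient by $E''$ is killed by $t^{d_n}$, so $t^{d_n}b_n\in E''_x$. Hence $E''_x$ is the direct sum of $\calO_xt^{d_n}b_n$ and a lattice in the span of $b_1,\dots,b_{n-1}$. By uniqueness of elementary divisors, the quotient by the latter lattice has type $(d_1,\dots,d_{n-1})$.

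By induction, $E''=\bigoplus\Omega^{n-i}$. So $Y$ is a single point, at which $h=0$, and $c(D,D)=1$. We may take $\nu=c-\one_{D=D'}$. \qed

\section{The spectrum}\label{s:spec}

In this section we prove Main Theorem \ref{th:main}(2). Let $k=\FF_q$ and $k_m=\FF_{q^m}$. Let $F$ be the function field of $C_{k_m}$, and let $\AA_F$ be its ring of adeles.

\subsection{Decomposition into lines}
By Lang's theorem for $\GL_N$, counting points turns an integral over a stack into a sum over its $k_m$-points, each weighted by the inverse of the order of its automorphism group. Thus $\phi_m(A)$ is the image of $e$ on the space of functions on $\frB(k_m)$.

Let $\chi$ be a character of $k_m^\times$. On functions transforming by $\chi$, the operator $e_j$ is the identity if $\chi^j=1$ and zero otherwise. Hence $e$ selects exactly the characters of order $n$.

Let $U=\prod_x\GL_n(\widehat\calO_x)$, and let $U'$ be the kernel of the homomorphism $U\to k_m^\times$ given by the determinant at $\infty$. Weil's uniformization gives
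\[
\frB(k_m)=\GL_n(F)\backslash\GL_n(\AA_F)/U'\varpi^{\ZZ},
\]
where $\varpi$ is viewed as a central element at $\infty$. By the Iwasawa decomposition, the averages in Proposition \ref{p:cusp}(1) are all the constant terms along maximal parabolic subgroups. The proof of that proposition applies equally to numerical functions, so $\phi_m(A)$ consists of cusp forms.

Let $\Pi_m$ be the set of cuspidal automorphic $\Qlbar$-representations $\pi$ of $\GL_n(\AA_F)$ satisfying the following conditions:
\begin{itemize}
\item $\varpi$ acts trivially on $\pi$;
\item $\pi_x$ is unramified for $x\neq\infty$;
\item $\pi_\infty$ is the twist of an unramified representation by $\chi\circ\det$, where $\chi$ is a tame character of $F_\infty^\times$ whose restriction to the units has order $n$.
\end{itemize}
The restriction of $\chi$ to the units is determined by the supercuspidal support of $\pi_\infty$. By multiplicity one \cite{Sh} and the uniqueness of spherical vectors,
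\begin{equation}\label{eq:lines}
\phi_m(A)\otimes\Qlbar=\bigoplus_{\pi\in\Pi_m}V_\pi,\qquad\dim V_\pi=1.
\end{equation}

The operators $T_D$ and $[a]$ are right convolutions on $\GL_n(\AA_F)$, so they preserve each $V_\pi$. Multiplication by any element of $\phi_m(A)$ is a linear combination of the operators $T_D[a]$. Therefore each $V_\pi$ is an ideal. A unital algebra which is a direct sum of one-dimensional ideals is a product of copies of the ground field. Hence $\phi_m(A)$ is semisimple, and its set of $\Qlbar$-points is $\Pi_m$.

The grading gives an action of $\mu_n(\Qlbar)$ on $\phi_m(A)\otimes\Qlbar$ by algebra automorphisms, with invariants $\phi_m(A_0)\otimes\Qlbar$. An element $\lambda$ multiplies functions by $\lambda^{\deg}$, so it permutes the lines in \eqref{eq:lines} by the corresponding unramified twist. Thus $\phi_m(A_0)$ is semisimple, and its set of $\Qlbar$-points is $\Pi_m/\mu_n$.

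\subsection{Passage to local systems}
We use the theorem of L.~Lafforgue \cite[Th\'eor\`eme VI.9 and Corollaire VII.5]{La}. It gives a bijection between cuspidal representations of $\GL_n(\AA_F)$ whose central character has finite order and irreducible $n$-dimensional $\ell$-adic Galois representations of $F$, unramified almost everywhere, whose determinant has finite order. The bijection is compatible with twists, with central characters, and with the local Langlands correspondence at every place.

Under this bijection, $\Pi_m$ corresponds to the irreducible lisse sheaves $\mathcal E$ on $(C-\infty)_{k_m}$ that satisfy two conditions. First, the inertia group at $\infty$ acts through a scalar character of order $n$. Such a character is tame and Frobenius-invariant, so it comes from a character of $k_m^\times$. Second, the Frobenius at $\infty$ acts trivially on $\det\mathcal E$, which is unramified there. Restriction to $(C-\infty)_{\overline k}$ therefore defines a map
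\begin{equation}\label{eq:bij}
\Pi_m/\mu_n\to X_m.
\end{equation}

An element of $X_m$ is irreducible by Section \ref{sss:tw}. It thus extends to a Weil sheaf over $k_m$, uniquely up to a twist by $\lambda^{\deg}$ with $\lambda\in\Qlbar^\times$. The twist multiplies the Frobenius eigenvalue of the determinant at $\infty$ by $\lambda^n$. So the extensions for which this eigenvalue equals $1$ form a single free $\mu_n$-orbit. They have determinant of finite order and are lisse sheaves, by \cite[1.3.4 and 1.3.14]{De}. Hence \eqref{eq:bij} is bijective.

The point $\infty$ and the uniformizer $\varpi$ are defined over $k$, so all these identifications commute with $\Gal(k_m/k)$. This completes the proof of Main Theorem \ref{th:main}. \qed

\begin{remark}\label{r:ind}
Suppose $n\mid q^m-1$, and let $\chi$ have order $n$. A bundle $E$ over $k_m$ supports a nonzero function transforming by $\chi$ if and only if $\chi\circ\det$ is trivial on $\Aut(E)$. This fails if $E$ is decomposable. If $E$ is indecomposable and the residue field of $\End(E)$ has degree $j$ over $k_m$, then $\det\Aut(E)=(k_m^\times)^{n/j}$. So the condition holds exactly when $E$ is absolutely indecomposable.

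Since $\mu_n$ acts freely on $\Pi_m$, all the spaces $\phi_m(A_d)$ have the same dimension. Thus $\#X_m$ equals $\#(\ZZ/n\ZZ)^\times$ times the number of absolutely indecomposable bundles of rank $n$ and any given degree. This agrees with the known fact that the latter number, computed in \cite{Sc}, does not depend on the degree; see \cite{Yu}.
\end{remark}

\section{Variants}\label{s:var}

\subsection{Gelfand--Graev level}\label{ss:tame}
Let $S\subset C(k)-\{\infty\}$ be finite and nonempty. Let $\frB_S$ be the stack of rank $n$ bundles $E$ with a basis $t=(t_1,\dots,t_n)$ of $E|_S$, modulo twisting by $\calO(\infty)$. We no longer use orientations.

Let $U_S$ be the product over $S$ of the groups of upper unitriangular matrices. It acts on $\frB_S$ on the right. For $v\in U_S$ put $\eta(v)=\sum_{x\in S}\sum_i(v_x)_{i,i+1}$. Let $\mathcal A^\pm$ consist of the functions $f\in\Mexp(\frB_S)$ of bounded support that satisfy
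\[
f(E,tv)=\psi(\pm\eta(v))f(E,t).
\]
The space in Theorem \ref{th:tame} is $\mathcal A^+$. Its reproducing kernel is
\[
\delta_x(z)=\Av_{v\in U_S}\psi(\eta(v))[\Isom(xv,z)].
\]
This function lies in $\mathcal A^+$ in the variable $z$, and in $\mathcal A^-$ in the variable $x$.

\subsubsection{Flags}
We use only divisors $D_i$ disjoint from $S$. Then $T_D$ acts on $\mathcal A^+$, and Lemma \ref{l:comm} holds as before. In Section \ref{ss:poinc}, replace the powers of $\Omega$ by the powers of $\omega=\Omega(S)$, which are trivialized along $S$ by the residue. Consider only \emph{aligned} flags, namely those with $t_i\in E_i|_S$ and $s_i|_S\equiv t_i$ modulo $E_{i-1}$.

For an aligned flag, the basis $t$ splits $E_{i+1}/E_{i-1}$ along $S$. This extension therefore has a class in
\[
\Ext^1(L_{i+1},L_i(-S))=H^1(C_K,\Omega(D_i-D_{i+1})),
\]
and we define $h$ and $P_D$ using these classes. Replacing $t$ by $tv$ adds $\eta(v)$ to the value of $h$ on a complete flag. Hence $P_D\in\mathcal A^+$.

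\subsubsection{Proof of Theorem \ref{th:tame}}
The proof of Theorem \ref{th:tri} applies without change, provided the local splittings at points of $S$ are chosen to lift $t$. Indeed, all the modifications there take place away from $S$.

We next prove the analogue of Theorem \ref{th:exp} for $f\in\mathcal A^-$. In the definition of $\frE(\sigma)$ we include a basis $t'$ of $E'|_S$. We require $t'_i\in E'_i|_S$ to lift the trivialization of $L_i$ for $i<j$, and $t'_i$ to lift the image of $t_i$ in $E/E_{j-1}$ for $i\geq j$. The space $W$ of Lemma \ref{l:step} becomes $\Ext^1(G,L_j(-S))$, which classifies extensions with a splitting along $S$. Its dual is $\Hom(\omega^{n-j-1}(D_j),G)$.

Change the splitting by $t'_i\mapsto t'_i+\beta_it'_j$ for $i>j$, where $\beta_i\in K^S$. This leaves $h(\sigma')$ unchanged. It multiplies $f$, and therefore $\Phi$, by $\psi(-\sum_x\beta_{j+1}(x))$. On the other hand, it adds $\sum_{x,i}\beta_i(x)s^{(i)}(x)$ to $\pair{s,\xi}$, where $s|_S=\sum_{i>j}s^{(i)}t_i$. Averaging over the $\beta_i$ shows that $\widehat\Phi(s)=0$ unless $s|_S=t_{j+1}$. The remaining $s$ are nonzero and correspond exactly to the aligned flags $\sigma^+$. This proves Lemma \ref{l:step} in the present setting, with no use of cuspidality.

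Now fix an open substack of $\frB_S$ of finite type, and represent its points by bundles of sufficiently large degree. The aligned flags of length one then form a nonempty affine space. Averaging over it as in Section \ref{sss:end} gives the expansion on this substack.

Apply the expansion to the function $x\mapsto\delta_x(z)$ and use \eqref{eq:inv}. We obtain $\delta_x=Z_xP_0$ on every open substack of finite type, where $Z_x$ is an integral of operators $T_D$ with exponential motivic coefficients. Hence every $f\in\mathcal A^+$ has the form $Z_fP_0$.

A Hecke operator that kills $P_0$ kills every $Z_fP_0$, by commutativity. So the action of $Z_f$ on $\mathcal A^+$ depends only on $f$. The argument of Section \ref{sss:formal} now shows that $f\cdot f'=Z_ff'$ is a commutative and associative product with unit $P_0$ and kernel $\delta_x\cdot\delta_y$.

Over a finite field, fix a nontrivial additive character. The same two facts show that $Z\mapsto ZP_0$ is an isomorphism from the algebra of operators generated by the $T_D$ onto the resulting algebra of functions. \qed

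\subsection{The untwisted case}
Let $k=\FF_q$. Regard an everywhere unramified cusp form on which $\varpi$ acts trivially as a function on $\frB(k_m)$ that does not depend on the orientation. It is supported on $\frB^\circ(k_m)$, by the proof of Proposition \ref{p:cusp}(2).

\begin{prop}\label{p:untw}
There is a kernel $\mathcal K_0\in\calM(\frB^\circ\times\frB^\circ\times\frB^\circ)$ with the following property. For every $m$, each nonzero Hecke eigenform $f$ of the above kind can be scaled so that
\[
f(x)f(y)=\sum_{z\in\frB^\circ(k_m)}\frac{\mathcal K_0(x,y,z)\,f(z)}{\#\Aut(z)}\qquad(x,y\in\frB^\circ(k_m)).
\]
\end{prop}
\begin{proof}
The proof of Theorem \ref{th:exp} uses nothing about $f$ except cuspidality, and it applies to numerical functions. Together with \eqref{eq:inv}, it gives $f(x)=\pair{Z'_xP_0,f}$. Here $Z'_x$ is a family of Hecke operators whose exponential motivic coefficient $\zeta'$ does not depend on $f$ or $m$.

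The transpose of $Z'_x$ acts on $f$ by a scalar $\lambda(x)$, so $f(x)=\lambda(x)\pair{P_0,f}$. We can therefore scale $f$ so that $\pair{P_0,f}=1$. By \eqref{eq:scale}, this normalization does not depend on the additive character. Then
\[
f(x)f(y)=\pair{Z'_x[\Isom(y,\cdot)],f}.
\]
Averaging over the nontrivial additive characters of $k_m$ replaces $\zeta'$ by $r(\zeta')$. This gives the kernel $\mathcal K_0$.
\end{proof}

Proposition \ref{p:untw} does not produce an algebra in $\calC_k$ with the untwisted cusp forms as its spectrum. In the twisted case, cusp forms are cut out by the motivic idempotent $e$. We do not know whether the untwisted cusp forms are the image of any motivic idempotent.

\end{document}
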